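\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{conv}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\Mod}{\operatorname{Mod}(S)}
\newcommand{\PSL}{\operatorname{PSL}_2}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Random $3$-manifolds are minimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

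\begin{abstract}
We prove that, with probability tending to one, a random Heegaard splitting of any genus $g\ge2$ dominates no other $3$-manifold with infinite fundamental group. In fact, no proper infinite quotient of its fundamental group is the group of an orientable $3$-manifold. The same holds for random homology spheres.
\end{abstract}

\maketitle

\section{Introduction}

A closed orientable $3$-manifold $M$ \emph{dominates} another one, $N$, if there is a map $M\to N$ of nonzero degree. Determining which manifolds a given $M$ dominates is a basic problem about maps between $3$-manifolds; see \cite[Question 1.1]{Wa}. Every $M$ dominates itself and every manifold with finite fundamental group, and $M$ is called \emph{minimal} if it dominates nothing else \cite{BB}. Minimality is hard to verify, since all targets must be excluded at once, and it has been established only for special families.

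We show that minimality is typical in the model of Dunfield and Thurston \cite{DT}. Let $S$ be a closed oriented surface of genus $g\ge2$, and fix two handlebodies $V$ and $W$ with boundary $S$. A probability measure $\mu$ on the mapping class group $\Mod$ determines a random walk $(w_n)$, and regluing $W$ by $w_n$ produces the \emph{random Heegaard splitting}
\[
M_n=V\cup_S w_nW .
\]
Throughout, $\mu$ has finite support and $G$ is the semigroup generated by that support.

\begin{theorem}\label{th:main}
Suppose that either
\begin{enumerate}
\item[(a)] $g\ge2$ and $G$ is a subgroup of finite index in $\Mod$, or
\item[(b)] $g\ge3$, $G$ is the Torelli group, and $V\cup_SW$ is a homology sphere.
\end{enumerate}
Then $M_n$ is minimal with probability tending to $1$. More precisely, with probability tending to $1$:
\begin{enumerate}
\item every homomorphism from $\pi_1M_n$ to the fundamental group of an orientable $3$-manifold is injective or has finite image, and
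\item every map of nonzero degree from $M_n$ to a closed orientable $3$-manifold with infinite fundamental group is homotopic to a homeomorphism.
\end{enumerate}
\end{theorem}

The target here is not fixed in advance, and may depend on $M_n$ in any way. Most of the work goes into the following almost sure statement, which applies to a wider class of walks.

\begin{theorem}\label{th:general}
Let $g\ge2$, and suppose that $G$ is a group containing an infinite normal subgroup of $\Mod$. Then for almost every sample path and all sufficiently large $n$:
\begin{enumerate}
\item every homomorphism from $\pi_1M_n$ to the fundamental group of an orientable $3$-manifold is injective or has virtually solvable image, and
\item every homomorphism with nonabelian image from $\pi_1M_n$ to a torsion-free discrete subgroup of $\PSL(\C)$ is an isomorphism onto that subgroup.
\end{enumerate}
\end{theorem}

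For example, if $V=W$ and $G$ is the Torelli group, then $b_1(M_n)=g$, and still $M_n$ eventually dominates no other hyperbolic manifold. It would not be enough to assume that $G$ is nonelementary, since the whole construction could then be lifted from a surface of smaller genus. Our proofs use compactness and give no rate of convergence.

\subsection*{Connections to previous work}
Soma \cite{So} showed that a closed $3$-manifold dominates only finitely many hyperbolic manifolds, and Liu \cite{Liu} proved finiteness theorems for general targets. Examples which are minimal for maps of degree one were given by Reid--Wang \cite{RW} and Reid--Wang--Zhou \cite{RWZ}. The results closest to ours are those of Boileau and Boyer \cite{BB}. They construct infinite families of minimal closed hyperbolic manifolds by Dehn filling small knot manifolds, such as twist knot exteriors, and their method studies the discrete characters of the fixed knot manifold. Each such family has bounded volume, whereas the volume of a random splitting grows linearly \cite{Ma10}. To our knowledge it was not known, in any genus $g\ge 2$, that a positive proportion of random splittings are minimal.

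On the random side, Maher \cite{Ma10} proved that $M_n$ is typically hyperbolic. Feller--Sisto--Viaggi \cite{FSV} built models for its metric, and used geometric limits to show that it is typically nonarithmetic and outside any given commensurability class. Those results concern the hyperbolic structure of $M_n$ itself. We have to control every discrete representation of $\pi_1M_n$, and so we work in the unknown target.

Our main algebraic tool is the theorem of Groves--Hull--Liang \cite{GHL} that $3$-manifold groups form an equationally noetherian family. Several of our steps adapt earlier ideas. Limits of discrete representations that are not faithful are studied in \cite{BS,BJM}. Ergodicity of the shift is used to transfer a property of special geodesics to almost every sample path in \cite{GM,KMPT}, and we use it in this way in Lemma \ref{lem:primitive}. The twisting argument in Proposition \ref{prop:orbits} goes back to Baumslag \cite{Bau}. Lemma \ref{lem:match} combines a matching estimate like those of \cite{CM} with a count of non-crossing pairings like that of \cite{GKr}, and Lemma \ref{lem:solvable} reduces modulo large primes as in \cite{DT}.

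\subsection*{Outline of paper}
A homomorphism defined on $\pi_1M_n$ gives a homomorphism $\rho$ defined on $\pi_1S$, and we follow the sequence $\rho\circ w_t$ for $0\le t\le n$. After the preliminaries of Section \ref{sec:background}, Section \ref{sec:limits} describes what happens at a time $t$ when $\rho\circ w_t$ kills no short element: the target must be hyperbolic, and must contain a long piece of a doubly degenerate manifold (Corollary \ref{cor:limit}). Section \ref{sec:kernels} shows that all but $o(n)$ times are of this kind, uniformly in $\rho$ (Proposition \ref{prop:faithful}). The reason is that the possible kernels lie in a countable compact space in which only the trivial subgroup has a finite orbit.

This produces many separating copies of $S$ in the target, which we study in Section \ref{sec:surfaces}. A priori they could move back and forth through it. Much backtracking would force coincidences in the random walk that are excluded in Section \ref{sec:matches}, and in Section \ref{sec:splitting} we conclude that one of the copies cuts the target into the two handlebodies of $M_n$ (Proposition \ref{prop:splitting}). Section \ref{sec:main} deals with solvable targets and completes the proofs.

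\section{Background}\label{sec:background}

Fix a hyperbolic metric on $S$, a point $p\in S$ with a lift $\tilde p\in\widetilde S$, and a finite generating set $\mathcal A$ of $\pi=\pi_1(S,p)$. For a handlebody $U$ with boundary $S$, let $K_U$ be the kernel of $\pi\to\pi_1U$. Then $K_{wU}=w(K_U)$ and
\[
\pi_1M_n=\pi/\bigl(K_V\cdot w_n(K_W)\bigr).
\]
From now on $G$ is a group containing an infinite normal subgroup $G_0$ of $\Mod$.

\subsection{Random walks and the curve complex}
Let $\CC$ be the curve complex of $S$, let $o$ be a vertex, and write $(\cdot\,|\,\cdot)$ for the Gromov product based at $o$. The boundary $\partial\CC$ is the space of minimal filling laminations \cite{Kl}. The group $G_0$ contains pseudo-Anosov elements \cite{Iv}. Their attracting laminations form a $\Mod$-invariant, hence dense, subset of $\mathcal{PML}(S)$. In particular $G$ is nonelementary and acts minimally on $\mathcal{PML}(S)$.

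Let $\Omega=(\operatorname{supp}\mu)^{\Z}$, with the product measure $\PP$ and the ergodic shift $\theta$. For $\omega\in\Omega$ define $w_t=w_t(\omega)$ by $w_0=1$ and $w_t=w_{t-1}\omega_t$ for all $t\in\Z$. Thus $w_k(\theta^t\omega)=w_t^{-1}w_{t+k}$.

Almost surely $w_{\pm k}o$ converges, as $k\to\infty$, to a uniquely ergodic lamination $\lambda^\pm(\omega)\in\partial\CC$ \cite{KM,Kl}. The two limits are independent and their distributions have no atoms. By minimality, these distributions have full support in $\mathcal{PML}(S)$. The walk has bounded steps and makes linear progress in $\CC$ \cite[Theorem 1.2]{Ma12}. Hence there is $c>0$ such that almost every $\omega$ satisfies, for some $k_0$,
\begin{equation}\label{eq:progress}
(w_{k}o\,|\,w_{l}o)\ge ck\quad\text{and}\quad (w_{-k}o\,|\,w_{-l}o)\ge ck\qquad\text{for all } l\ge k\ge k_0 .
\end{equation}
We also use the exponential decay of shadows \cite[Section 2.4]{Ma12}: there are $C_\mu>0$ and $\beta\in(0,1)$ such that for all $y\in\CC$ and all $k,r\ge0$,
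\begin{equation}\label{eq:shadow}
\PP\bigl[(w_ko\,|\,y)\ge r\bigr]\le C_\mu\beta^r .
\end{equation}

\subsection{Kleinian surface groups}
Let $\sigma\colon\pi\to\PSL(\C)$ be discrete and faithful, and put $N_\sigma=\HH^3/\sigma(\pi)$. We need the following results. The first two are due to Thurston and Bonahon \cite{Th,Bon}; see also \cite{CEG}.

\begin{enumerate}
\item[(K1)] The manifold $N_\sigma$ is homeomorphic to $S\times\R$. At most two points of $\partial\CC$ are ending laminations of $\sigma$. If $\lambda\in\partial\CC$ is not one of them, then every geodesic lamination containing $\lambda$ is realized by a pleated surface inducing $\sigma$.
\item[(K2)] If $\sigma$ has two ending laminations $\lambda^\pm\in\partial\CC$, it is called \emph{doubly degenerate}. Its limit set is then the whole sphere. Any sequence of loops of bounded length in $N_\sigma$ representing simple curves that converge to $\lambda^\pm$ exits the corresponding end.
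\item[(K3)] (Covering theorem \cite{Th,Can}.) Suppose that $\sigma$ is doubly degenerate and that $N_\sigma$ covers a hyperbolic manifold $N$. Then either the covering is finite, or a finite index subgroup of $\sigma(\pi)$ is the fiber group of a finite cover of $N$ that fibers over the circle.
\item[(K4)] (J\o rgensen--Klein \cite{JK}.) If representations $\rho_i\colon\pi\to\PSL(\C)$ with discrete nonelementary images converge to $\rho$, then $\rho$ has discrete nonelementary image, and $\ker\rho\subseteq\ker\rho_i$ for large $i$.
\end{enumerate}

\subsection{Targets}
Geometrization reduces the study of $3$-manifold groups to three kinds of action.

\begin{df}[Targets]
A \emph{target} is a finitely generated group $\Gamma$ that is not virtually solvable, together with an action on a space $X$ of one of the following kinds.
\begin{itemize}
\item \emph{Kleinian:} $\Gamma$ is a torsion-free discrete subgroup of $\PSL(\C)$, and $X=\HH^3$.
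\item \emph{Fuchsian:} $\Gamma$ is a discrete subgroup of $\operatorname{Isom}(\HH^2)\subset\PSL(\C)$ containing no reflections, and $X=\HH^2$.
\item \emph{Tree:} $X$ is a simplicial tree on which $\Gamma$ acts with no inversions and no global fixed point, edge stabilizers are abelian, and no nontrivial element fixes a segment of length $5$.
\end{itemize}
\end{df}

\begin{lemma}\label{lem:reduce}
Let $\Gamma$ be a finitely generated subgroup of the fundamental group of an orientable $3$-manifold. If $\Gamma$ is not virtually solvable, then it is isomorphic to a Kleinian target or it surjects onto a Fuchsian or tree target.
\end{lemma}

\begin{proof}
By passing to a compact core and doubling, we may assume that the manifold is closed. If $\Gamma$ fixes no vertex in the Bass--Serre tree of the prime decomposition, it is a tree target. Otherwise we may assume that the manifold is irreducible. It is not covered by a torus bundle, so its JSJ splitting is $4$-acylindrical \cite{WZ,CS}. Therefore $\Gamma$ is a tree target or lies in the group of a geometric piece. If the piece is hyperbolic we are done. If it is Seifert fibered, its base orbifold is hyperbolic and has no reflector curves, and we take the image of $\Gamma$ in the orbifold group.
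\end{proof}

Discreteness, or acylindricity, gives the following standard properties of the axes of loxodromic elements of a target. Distinct axes have no common endpoint. The stabilizer of an axis $A$ is virtually cyclic, and its subgroup preserving the orientation of $A$ is infinite cyclic. For each $r$ there is a bound on the length of a segment of $A$ that lies within distance $r$ of a translate $\gamma A\ne A$.

The next statement is proved in \cite{GHL} for $3$-manifold groups, and follows from the Hilbert basis theorem for $\PSL(\C)$. All the targets that we consider come from Lemma \ref{lem:reduce} or are Kleinian, so we assume from now on that \emph{tree targets are $3$-manifold groups}.

\begin{theorem}[Groves--Hull--Liang]\label{th:ghl}
Every subset $E\subseteq\pi$ has a finite subset $E_0$ such that any homomorphism from $\pi$ to a $3$-manifold group, or to $\PSL(\C)$, that kills $E_0$ also kills $E$.
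\end{theorem}

\section{Eventually faithful sequences and their limits}\label{sec:limits}

A sequence of homomorphisms $\rho_i$ defined on $\pi$ is \emph{eventually faithful} if each nontrivial element of $\pi$ is killed by only finitely many of them. In this section we show that the kernels of such a sequence can approach at most two points of $\partial\CC$.

For $\lambda\in\partial\CC$, let $\hat\lambda\subset T^1S$ be the compact set of vectors tangent to geodesics that do not cross $\lambda$ transversely. These geodesics are the leaves of $\lambda$ and the diagonals of its complementary polygons. If simple closed geodesics converge to $\lambda$ in $\CC\cup\partial\CC$, then they eventually lie in any given neighborhood of $\hat\lambda$ \cite{Kl}. The same is true of the closed geodesics $\psi^k(x)$, where $1\neq x\in\pi$ and $\psi$ is pseudo-Anosov with attracting lamination $\lambda$, because their intersection numbers with $\lambda$ tend to zero.

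\begin{df}[Hidden laminations]
A lamination $\lambda\in\partial\CC$ is \emph{visible} for the sequence $(\rho_i)$ if $\hat\lambda$ has a neighborhood $U$ such that, for all large $i$, no closed geodesic contained in $U$ is killed by $\rho_i$. Otherwise $\lambda$ is \emph{hidden}.
\end{df}

\begin{proposition}\label{prop:hidden}
Every eventually faithful sequence of epimorphisms $\rho_i$ from $\pi$ to targets has a subsequence with at most two hidden laminations. The subsequence can be chosen so that, if there are two, then the targets are Kleinian and the $\rho_i$ converge after conjugation to a doubly degenerate representation with these two ending laminations.
\end{proposition}

\begin{proof}
We may assume that the targets $(\Gamma_i,X_i)$ are all of one kind. Put
\[
\|\rho_i\|=\inf_{z\in X_i}\max_{a\in\mathcal A}d(z,\rho_i(a)z),
\]
and choose $z_i\in X_i$ attaining the infimum up to an error tending to zero. For trees, Serre's lemma gives $\|\rho_i\|\ge1/2$. If the $X_i$ are trees, or if $\|\rho_i\|\to\infty$, divide the metric of $X_i$ by $\|\rho_i\|$. Otherwise we may assume that $\|\rho_i\|$ is bounded, and we leave the metric unchanged. In every case the $X_i$ are uniformly hyperbolic, and after passing to a subsequence the pseudometrics $d(\rho_i(y)z_i,\rho_i(y')z_i)$ on $\pi$ converge pointwise to a pseudometric $d_\infty$.

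Say that $\lambda$ is \emph{realized} if there is $A\ge1$ such that
\[
d_\infty(y,y')\ge A^{-1}d(y\tilde p,y'\tilde p)-A
\]
whenever $y\tilde p$ and $y'\tilde p$ are within $\operatorname{diam}S+1$ of a single lift of a geodesic in $\hat\lambda$. A realized lamination is visible. Indeed, given $\ell$, choose $U$ so that every segment of length $\ell$ of a geodesic in $U$ lifts to within distance $1$ of such a lift. Only finitely many elements $y^{-1}y'$ occur along these segments. So for large $i$, the orbit map of $\rho_i$ sends the orbit points along a lift of any geodesic in $U$ to an $\ell$-local quasigeodesic in $X_i$, with constants independent of $\ell$. For large $\ell$ this is a global quasigeodesic. It is unbounded, so a closed geodesic in $U$ cannot be killed by $\rho_i$.

Suppose first that we did not rescale. After conjugating within $\operatorname{Isom}(X_i)$ and passing to a subsequence, $\rho_i$ converges to a representation $\sigma$, which is discrete and faithful by (K4). The set $\hat\lambda$ is a finite union of laminations containing $\lambda$. So by (K1), every $\lambda$ that is not an ending lamination of $\sigma$ is realized. If two laminations are hidden, then $\sigma$ is doubly degenerate. In that case it preserves no plane, and the targets are not Fuchsian.

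Now suppose that we rescaled. Then $d_\infty$ comes from an action of $\pi$ on an $\R$-tree with no global fixed point \cite{Bes,Pau}. The usual proof that arc stabilizers are cyclic needs only eventual faithfulness, as we now recall. Suppose that noncommuting elements $u,v$ fix an arc. If the $X_i$ are trees and $\|\rho_i\|$ is bounded, then $\rho_i(u)$ and $\rho_i(v)$ fix a common edge for large $i$. If they are trees and $\|\rho_i\|\to\infty$, then $\rho_i([u,v])$ fixes a long segment. Either way $\rho_i([u,v])=1$ for large $i$, which is impossible. If $X_i$ is $\HH^2$ or $\HH^3$, choose two noncommuting elements of the commutator subgroup of $\langle u,v\rangle$. Seen from the midpoints of segments approximating the arc, their images converge to the identity in the original metric. By the Zassenhaus lemma these images commute for large $i$, which is again impossible.

By Skora's theorem \cite{Sk}, the minimal subtree is dual to a measured lamination $\eta$. Let $\lambda\in\partial\CC$ be different from the support of $\eta$. Every geodesic in $\hat\lambda$ accumulates on $\lambda$, and so crosses $\eta$. By compactness, all sufficiently long segments in $\hat\lambda$ have $\eta$-measure at least $1$. Geodesics of $\widetilde S$ project monotonically to the dual tree, so $\lambda$ is realized. Thus at most one lamination is hidden in this case.
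\end{proof}

To control geometric limits as well, we need one more property of the limit points of the walk. Call a pair of distinct points of $\partial\CC$ \emph{primitive} if no doubly degenerate group $\sigma(\pi)$ with these ending laminations is properly contained in a torsion-free Kleinian group.

\begin{lemma}\label{lem:primitive}
The pair $(\lambda^-(\omega),\lambda^+(\omega))$ is almost surely primitive.
\end{lemma}

\begin{proof}
Suppose that $N_\sigma$ properly covers $N$, and apply (K3). In the fibered case, a lift of $\lambda^+$ to a finite cover of $S$ is fixed by a pseudo-Anosov map, so $\lambda^+$ lies in a fixed countable set. Otherwise $N$ is a line bundle over a closed surface $S'$, and the covering is induced by a covering $S\to S'$ of degree greater than $1$. If the bundle is twisted, then the lifts of $\lambda^-$ and $\lambda^+$ to a finite regular cover of $S'$ are exchanged by a deck transformation. So $\lambda^+$ lies in a countable set determined by $\lambda^-$. Both of these events have probability zero, as does the event $\lambda^-=\lambda^+$.

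It remains to consider the event that $\lambda^-$ and $\lambda^+$ are lifted under a single proper covering $S\to S'$ with $S'$ orientable. This event is $\theta$-invariant. When it occurs, the Teichm\"uller geodesic from $\lambda^-$ to $\lambda^+$ projects into the locus of Riemann surfaces that are proper unbranched covers, which lies in a proper closed subvariety of moduli space. The pairs in $\mathcal{PML}(S)^2$ that span a geodesic leaving this subvariety form a nonempty open set, which has positive probability. By ergodicity the event has probability zero.
\end{proof}

\begin{corollary}\label{cor:limit}
Let $(\rho_i)$ be an eventually faithful sequence whose images are targets. Suppose that $\rho_i$ kills simple curves $\delta_i^\pm$, that $\delta_i^\pm\to\lambda^\pm$, and that $(\lambda^-,\lambda^+)$ is primitive. Then $\rho_i(\pi)$ is Kleinian for large $i$.

Moreover, let $\Gamma_i\supseteq\rho_i(\pi)$ be any torsion-free Kleinian groups. After conjugating and passing to a subsequence, $\rho_i$ converges to a doubly degenerate $\sigma$ with ending laminations $\lambda^\pm$, and $\Gamma_i$ converges geometrically to $\sigma(\pi)$.
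\end{corollary}

\begin{proof}
Both $\lambda^-$ and $\lambda^+$ are hidden for every subsequence, so Proposition \ref{prop:hidden} gives everything except the last assertion. Any geometric limit of the $\Gamma_i$ contains the nonelementary group $\sigma(\pi)$. It is therefore discrete and torsion-free, and by primitivity it equals $\sigma(\pi)$.
\end{proof}

\section{Kernels along a random path}\label{sec:kernels}

Let $\KK_0$ be the set of kernels of those epimorphisms from $\pi$ to targets that factor through the fundamental group of some handlebody with boundary $S$. Let $\KK$ be its closure in the compact space $2^\pi$. The points of $\KK$ are normal subgroups of $\pi$, and $\Out(\pi)$ acts on $\KK$ by homeomorphisms. The goal of this section is Proposition \ref{prop:faithful}, which says that the random walk keeps every point of $\KK$ near the trivial subgroup for most of the time.

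\begin{lemma}\label{lem:countable}
The space $\KK$ is countable, and each of its members is contained in a member of $\KK_0$.
\end{lemma}

\begin{proof}
Given $K\in\KK$, let $E_0\subseteq K$ be the finite set from Theorem \ref{th:ghl}. Containing $E_0$ is an open condition, so some member of $\KK_0$ contains $E_0$, and hence $K$. Taking limits, every member of $\KK$ that contains $E_0$ contains $K$. Thus $K$ is the least member of $\KK$ containing $E_0$, and there are only countably many finite sets $E_0$.
\end{proof}

To classify the finite orbits in $\KK$ we will twist along the curves provided by the next lemma.

\begin{lemma}\label{lem:pants}
Let $\rho\colon\pi\to\Gamma$ be an epimorphism to a target that factors through a handlebody $U$. Then there is a pair of pants in $S$, with connected complement, whose boundary curves map to loxodromic elements with axes in three different $\Gamma$-orbits.
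\end{lemma}

\begin{proof}
We first show that some primitive element of the free group $\pi_1U$ has loxodromic image. For trees this follows from Serre's lemma, because the product of two distinct basis elements is primitive. In the other cases, suppose that it fails, and take two basis elements with noncommuting images $a,b$. If $a$ is parabolic, then $b$ moves its fixed point, so $|\tr(a^kb)|\to\infty$, a contradiction. The same applies to $b$. So the target is Fuchsian and $a,b$ are rotations with different centers, which implies $\tr[a,b]>2$.

Consider the triples $(x,y,z)=(\tr a',\tr b',\tr a'b')$, where $(a',b')$ runs over the lifts to $\operatorname{SL}_2(\R)$ of the pairs Nielsen equivalent to $(a,b)$. Their closure lies in $[-2,2]^3$. It is invariant under permutations, under changing two signs, and under $z\mapsto xy-z$. Choose a point of it maximizing $x^2+y^2+z^2$, with $x\ge y\ge|z|$. Maximality gives $z\ge xy/2$, and therefore
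\[
\tr[a,b]+2=x^2+y^2+z^2-xyz\le x^2+(2-x)y^2\le 3x^2-x^3\le4 .
\]
This contradiction proves the claim.

So let $a$ be the loxodromic image of a basis element, with axis $A$ and translation length $\ell(a)$. Since $\Gamma$ is not virtually cyclic, the image $b$ of some other element of the basis has $bA\ne A$. Then $A$ and $bA$ have no common endpoint. It follows that for large $m$ the element $a^mb$ is loxodromic, with translation length $m\ell(a)+O(1)$, and that its axis stays within a fixed distance of $A$ for length $m\ell(a)-O(1)$.

For large $m$, the element $a^mb$ is not a proper power. For if $a^mb=d^k$ with $k\ge2$, then $A$ and $dA$ stay close for length at least $m\ell(a)/2-O(1)$. This forces $dA=A$, and so $bA=A$. Hence $\ell(a^mb)$ is the least translation length along the axis of $a^mb$. Choose a large $m$ with $\ell(a)<\ell(a^mb)<\ell(a^{m+1}b)$. The axes of these three elements lie in different orbits.

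The three elements are the images of $x_1$, $x_2$ and $x_1x_2$ for some basis $x_1,\dots,x_g$ of $\pi_1U$. Every automorphism of $\pi_1U$ is induced by a homeomorphism. So we may write $U$ as the product of an interval and a disk with $g$ holes, in such a way that $x_1$, $x_2$ and $x_1x_2$ encircle the first hole, the second hole, and both. These curves bound the required pair of pants in the top face.
\end{proof}

\begin{proposition}\label{prop:orbits}
Every nontrivial $K\in\KK$ has infinite $G$-orbit.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:countable} we have $K\subseteq\ker\rho$ for some $\rho$ as in Lemma \ref{lem:pants}.

We begin with the case $G=\Mod$. Finitely many nontrivial normal subgroups of $\pi$ always have nontrivial intersection. So if the orbit of $K$ is finite, then $K$ contains a nontrivial characteristic subgroup $K'$ of $\pi$. Let $\alpha_1,\alpha_2,\alpha_3$ be the curves from Lemma \ref{lem:pants}, chosen to miss $p$, and let $T$ be the product of the Dehn twists about them. The graph $\Theta$ dual to the curves has two vertices joined by three edges, and collapsing $S$ to $\Theta$ gives an epimorphism $\kappa\colon\pi\to\pi_1\Theta\cong F_2$. We claim that $\kappa$ kills $K'$.

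Let $x\in K'$ be represented by a loop crossing $\alpha_{i_1},\dots,\alpha_{i_s}$ in order. Then $T^m(x)x^{-1}=c_1^m\cdots c_s^m$, where $c_j$ is a conjugate of $\alpha_{i_j}^{\pm1}$ that does not depend on $m$. Writing $d_j=\rho(c_j)$ and $k_j=1$, we obtain
\begin{equation}\label{eq:twist}
d_1^{k_1m}\cdots d_s^{k_sm}=1\qquad\text{for all }m .
\end{equation}
To any expression of this form associate the element $e_{i_1}^{k_1}\cdots e_{i_s}^{k_s}$ of the group $\langle e_1,e_2,e_3\mid e_1^2,e_2^2,e_3^2\rangle$. If $d_j$ and $d_{j+1}$ have the same axis, then $i_j=i_{j+1}$, so they have the same translation length and $d_{j+1}=d_j^{\pm1}$. We can then merge the two factors, and we can delete any factor with $k_j=0$. These moves preserve \eqref{eq:twist} and the associated element.

When no move applies, the expression must be empty. Otherwise consecutive axes have no common endpoint, so for large $m$ the partial products trace a broken geodesic with long segments and bounded backtracking, and such a path cannot close up. Thus $e_{i_1}\cdots e_{i_s}=1$. A reduced edge path in $\Theta$ never uses the same edge twice in succession, so $\kappa(x)=1$, as claimed.

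The kernels of all epimorphisms $\pi\to F_2$ form a single $\Aut(\pi)$-orbit \cite{GK}, so they all contain $K'$. But their intersection is trivial. Indeed, $\pi$ is fully residually free \cite{Bau}, and a nontrivial element of a nonabelian free group survives in some retraction onto a free factor of rank two. This contradiction settles the case $G=\Mod$.

For general $G$, consider the closure of the $\Mod$-orbit of $\ker\rho$. It is compact and countable, so its last nonempty Cantor--Bendixson derivative is a finite invariant set. By the first case, that set consists of the trivial subgroup. Hence there are $\phi_i\in\Mod$ such that $(\rho\circ\phi_i)$ is eventually faithful. By Proposition \ref{prop:hidden}, after passing to a subsequence, the attracting lamination of some pseudo-Anosov $\psi\in G_0$ is visible. Fix a large $i$ and a nontrivial $x\in\phi_i^{-1}(K)$. Then $\psi^k(x)\notin\phi_i^{-1}(K)$ for all large $k$. So no positive power of $\phi_i\psi\phi_i^{-1}\in G_0$ preserves $K$.
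\end{proof}

Call $\omega\in\Omega$ \emph{equidistributed} if $\frac1n\sum_{t=1}^n\delta_{\theta^t\omega}$ converges weakly to $\PP$. Almost every $\omega$ has this property. In the next statement, the subgroups $K_n$ are allowed to depend on the whole of $\omega$.

\begin{proposition}\label{prop:faithful}
Let $\omega$ be equidistributed, let $(K_n)$ be any sequence in $\KK$, and let $1\ne x\in\pi$. Then the number of $t\in[0,n]$ with $x\in w_t^{-1}(K_n)$ is $o(n)$.
\end{proposition}

\begin{proof}
Let $\mathsf m$ be a weak limit point of the measures $\frac1n\sum_{t=1}^n\delta_{(\theta^t\omega,\,w_t^{-1}K_n)}$ on the compact space $\Omega\times\KK$. It projects to $\PP$, and it is invariant under the map $(\omega',K)\mapsto(\theta\omega',w_1(\omega')^{-1}K)$. Containing $x$ is an open and closed condition on $K$, and $\KK$ is countable. So it suffices to show that $\mathsf m(\Omega\times\{K\})=0$ for each nontrivial $K$.

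For every finite subset $E$ of the orbit $GK$ and every $k\ge0$, invariance gives
\[
\mathsf m(\Omega\times\{K\})\le\sum_{K'\in E}\PP[w_kK=K']+\mathsf m\bigl(\Omega\times(GK\setminus E)\bigr).
\]
The orbit is infinite by Proposition \ref{prop:orbits}, so the operator $\sum_\phi\mu(\phi)\phi$ has no nonzero fixed vector in $\ell^2(GK)$. By the mean ergodic theorem, the Ces\`aro averages over $k$ of the first term tend to zero. The second term tends to zero as $E$ exhausts $GK$.
\end{proof}

\section{Non-crossing matches in a random path}\label{sec:matches}

We next bound the number of coincidences of a certain kind in a sample path. Recall the constant $c$ from \eqref{eq:progress}.

\begin{df}[Matches]
Let $B\subset\Out(\pi)$ be finite and let $L\ge1$ be an integer. A pair of times $(t,t')$ is a \emph{$(B,L)$-match} if $t+L\le t'$ and, for some $h\in B$ and some choice of sign,
\[
\bigl(w_{t'}^{-1}w_{t'+L}\,o\ \big|\ h\,w_t^{-1}w_{t\pm L}\,o\bigr)\ge cL/2 .
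\]
A family of matches is \emph{non-crossing} if it has no two members $(t,t')$ and $(s,s')$ with $t<s<t'<s'$.
\end{df}

\begin{lemma}\label{lem:match}
Given $B$ and $\eta>0$, the following holds for every sufficiently large $L$. Almost surely, for all large $n$, every non-crossing family of $(B,L)$-matches in $[0,n]$ has fewer than $\eta n$ distinct right endpoints.
\end{lemma}

\begin{proof}
A family violating the conclusion has a subfamily of $m=\lceil\eta n/L\rceil$ matches whose right endpoints are distinct and congruent modulo $L$. We may assume $m\le n$. Such a subfamily is determined by its set of right endpoints and its multiset of left endpoints. Indeed, the least right endpoint must be paired with the greatest left endpoint below it, and so on. The number of possibilities is therefore at most $\binom{n+m}{m}^2\le(2eL/\eta)^{2m}$.

Fix one possibility, and examine its pairs $(t,t')$ in increasing order of $t'$. The steps $\omega_s$ with $s\le t'$ determine $w_t^{-1}w_{t\pm L}$, and they determine whether the earlier pairs are matches. They are independent of $w_{t'}^{-1}w_{t'+L}$. By \eqref{eq:shadow}, the conditional probability that $(t,t')$ is a match is at most $2|B|C_\mu\beta^{cL/2}$. So a violating family exists with probability at most
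\[
\bigl(2|B|C_\mu\,\beta^{cL/2}\,(2eL/\eta)^2\bigr)^m .
\]
For large $L$ this decays exponentially in $n$, and the Borel--Cantelli lemma applies.
\end{proof}

\section{Surfaces in the target manifold}\label{sec:surfaces}

Choose $k_0$ and a compact set $Q\subset\Omega$ of positive measure such that every point of $Q$ satisfies \eqref{eq:progress} and has a primitive pair of limit laminations. For a point of $Q$, let $\dots<\tau_{-1}<\tau_0=0<\tau_1<\cdots$ be the times at which its $\theta$-orbit lies in $Q$. Kac's lemma gives $\int_Q\tau_1\,d\PP=1$. By Lusin's theorem, for each rational $\epsilon>0$ there is a compact set $Q_\epsilon\subseteq Q$ on which every $\tau_k$ is defined and continuous, with $\int_{Q_\epsilon}\tau_1\,d\PP>1-\epsilon$.

\begin{conv}\label{conv}
In this section and the next, $\omega$ is a fixed equidistributed point of $\Omega$. We assume that it satisfies the ergodic theorem for $1_Q$ and for each $\tau_11_{Q_\epsilon}$, and the conclusion of Lemma \ref{lem:match} for all $B$, all rational $\eta$ and all the corresponding $L$. Almost every $\omega$ has these properties.

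For each $n$ in an infinite set of integers, we are given a homomorphism $\rho^n\colon\pi\to\Gamma_n$ that kills $K_V$ and $w_n(K_W)$ and whose image is a target. If the image is Kleinian, then $\Gamma_n$ is a torsion-free Kleinian group containing it. We write $\rho_t=\rho^n\circ w_t$, suppressing $n$. Constants may depend on $\omega$ and on the sequence $(\rho^n)$, but not on $n$.
\end{conv}

By Proposition \ref{prop:faithful}, we can choose $R_n\to\infty$ so slowly that all but $o(n)$ times $t\in[0,n]$ are \emph{clear}. This means that $R_n\le t\le n-R_n$ and that $\rho_t$ kills no nontrivial element of word length at most $R_n$. A time $t$ is \emph{good} if it is clear and $\theta^t\omega\in Q$. There are $(\PP(Q)+o(1))n$ good times.

\begin{lemma}\label{lem:good}
For large $n$ the target is Kleinian. Put $N_n=\HH^3/\Gamma_n$. There is a constant $D$ such that, for large $n$ and each good time $t$, the homomorphism $\rho_t$ is induced by a smooth $D$-Lipschitz embedding $f_t\colon S\to N_n$. Its image $F_t$ has diameter at most $D$ and separates $N_n$.
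\end{lemma}

\begin{proof}
Let $t=t_n$ be any sequence of good times, and pass to a subsequence on which $\theta^{t}\omega\to\omega'\in Q$. The sequence $(\rho_{t})$ is eventually faithful. If $\delta_V,\delta_W$ are fixed meridians of $V,W$, then $\rho_t$ kills the curves
\[
w_t^{-1}\delta_V=w_{-t}(\theta^t\omega)\,\delta_V\qquad\text{and}\qquad w_t^{-1}w_n\delta_W=w_{n-t}(\theta^t\omega)\,\delta_W .
\]
Since \eqref{eq:progress} holds uniformly on $Q$, these curves converge to $\lambda^-(\omega')$ and $\lambda^+(\omega')$. By Corollary \ref{cor:limit} the targets are eventually Kleinian, and a subsequence converges both algebraically and geometrically to some $N_\sigma$. A level surface of $N_\sigma$ then gives uniformly Lipschitz embeddings inducing $\rho_t$ along the subsequence. As the sequence $(t_n)$ was arbitrary, $D$ exists.

Since $N_n$ is aspherical, $f_t\circ w_t^{-1}$ extends over $M_n$, in which $S$ bounds. So $F_t$ is null-homologous, and hence separates.
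\end{proof}

We call the $F_t$ \emph{good surfaces}, and we write $x_t=f_t(p)$. The proof above gives a procedure that we will use repeatedly, and that we call \emph{taking a limit at} a sequence of good times $(t_n)$. Conjugate so that a lift of $f_{t_n}$ is $\rho_{t_n}$-equivariant and sends $\tilde p$ to a fixed point $O\in\HH^3$. Then pass to a subsequence on which $\theta^{t_n}\omega\to\omega'$, $\rho_{t_n}\to\sigma$ and $\Gamma_n\to\sigma(\pi)$. Here $\sigma$ is doubly degenerate with ending laminations $\lambda^\pm(\omega')$. For large $n$, any given compact subset of $N_\sigma$ embeds nearly isometrically in $N_n$, and any ball of fixed radius about $x_{t_n}$ lies in the image of such an embedding. In this way we regard objects at bounded distance from $x_{t_n}$ as lying in $N_\sigma$. In particular, $f_{t_n}$ then induces $\sigma$.

\begin{lemma}\label{lem:nearby}
For each $r$ there is a finite symmetric set $B(r)\subset\Out(\pi)$ with the following property. Let $t_n,t_n'$ be good times with $d(x_{t_n},x_{t_n'})\le r$, and take limits $(\omega',\sigma)$ at $(t_n)$ and $(\omega'',\sigma'')$ at $(t_n')$. After passing to a subsequence, $f_{t_n'}\colon S\to N_\sigma$ is a homotopy equivalence inducing $\sigma\circ h$ for some $h\in B(r)$, and
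\[
h\{\lambda^-(\omega''),\lambda^+(\omega'')\}=\{\lambda^-(\omega'),\lambda^+(\omega')\}.
\]
\end{lemma}

\begin{proof}
The two geometric limits differ only in their base points. So $\sigma''$ is conjugate to $\sigma\circ h$ for an automorphism $h$, and the displayed equality compares their ending laminations. We can choose $h$ in its outer class so that $\sigma(h(a))$ moves $O$ by at most $r'$ for each $a\in\mathcal A$, where $r'$ depends only on $r$ and $D$. It therefore suffices to show that only finitely many $y\in\pi$ satisfy $d(O,\sigma(y)O)\le r'$ for at least one limit $\sigma$.

Suppose that $y_1,y_2,\dots$ are distinct such elements. Choose $n_k\to\infty$ and good times $s_k$ for $n_k$ such that $\rho_{s_k}(y_k)$ moves $O$ by at most $r'+1$ and $\rho_{s_k}$ is injective on the ball of radius $|y_k|+k$ in $\pi$. Take a limit $\sigma_\infty$ at $(s_k)$. By geometric convergence, a subsequence of $\rho_{s_k}(y_k)$ converges to $\sigma_\infty(y)$ for some $y\in\pi$. Since the geometric limit is discrete, $\rho_{s_k}(y_k)=\rho_{s_k}(y)$ for large $k$ in the subsequence. Hence $y_k=y$ for these $k$, a contradiction.
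\end{proof}

We know little about $\rho_t$ when $t$ is not good. The next lemma shows that a stretch of such times can nevertheless be crossed within a ball whose radius is linear in its length. Represent the elements of $\operatorname{supp}\mu$ by $\Lambda$-bilipschitz diffeomorphisms, and each $w_t$ by the corresponding composition. Fix systems $\Delta_V,\Delta_W$ of $g$ disjoint meridians that cut $V,W$ into balls.

\begin{lemma}\label{lem:homotopy}
There is $C\ge1$ such that the following hold for large $n$ and every good time $t$.
\begin{enumerate}
\item If $t'>t$ is good, then $f_{t'}$ is homotopic to $f_t\circ w_t^{-1}w_{t'}$ within the ball of radius $C(t'-t)$ about $x_t$.
\item The curves $f_t(w_t^{-1}\Delta_V)$ are null-homotopic in the ball of radius $Ct$ about $x_t$. The curves $f_t(w_t^{-1}w_n\Delta_W)$ are null-homotopic in the ball of radius $C(n-t)$ about $x_t$.
\end{enumerate}
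\end{lemma}

\begin{proof}
A geodesic joining the ends of a path of length at most $\ell$, where $\ell\ge2$, lies within $O(\log\ell)$ of the path. Also, the convex hull of a subset of $\HH^3$ lies within a universal distance of the union of the geodesics joining its points. Consequently, if any two points of $Y\subset\HH^3$ are joined in $Y$ by a path of length at most $\ell$, then the convex hull of $Y$ lies within $O(\log\ell)$ of $Y$.

The curves in (2) lift to loops of length $O(\Lambda^t)$ and $O(\Lambda^{n-t})$ respectively. Contracting the loops in their convex hulls proves (2).

For (1), we first note that there is $C_0$ such that, for large $n$, every good $t'$ and every $z\in\HH^3$, one of the segments $[z,\rho_{t'}(a)z]$ with $a\in\mathcal A$ passes within $C_0$ of $\tilde f_{t'}(\tilde p)$. Otherwise we could take a limit in which the points $z$ converge to a point of $\partial\HH^3$ fixed by $\sigma(\pi)$.

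Now lift $f_{t'}$ and $u=f_t\circ w_t^{-1}w_{t'}$ to maps $\tilde f_{t'}$ and $\tilde u$ that are equivariant for the same homomorphism. Let $E\subset\widetilde S$ be a fixed disk containing a fundamental domain, the point $\tilde p$, and all $a\tilde p$ with $a\in\mathcal A$. The map $\tilde u$ is $D\Lambda^{t'-t}$-Lipschitz, so the convex hull $H$ of $\tilde u(E)$ lies within $O(t'-t)$ of $\tilde u(E)$. Taking $z=\tilde u(\tilde p)$, we see that $\tilde f_{t'}(E)$ lies in a neighborhood of $H$ of bounded radius. That neighborhood is convex, so it contains the straight line homotopy from $\tilde u|_E$ to $\tilde f_{t'}|_E$. Since $\tilde u(E)$ projects into $F_t$, this proves (1).
\end{proof}

\begin{lemma}\label{lem:exit}
Take a limit at $(t_n)$. Let $(s_k)_{k\in\Z}$ be an increasing sequence of integers such that, for each $k$, the time $t_n+s_k$ is good for large $n$. Let $Y=S\times[-y,y]\subset N_\sigma$. Then for each sufficiently large $k$ and all large $n$, the surfaces $F_{t_n+s_{-k}}$ and $F_{t_n+s_k}$ lie in different components of $N_\sigma\setminus Y$.
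\end{lemma}

\begin{proof}
For fixed $k$, the homotopy of Lemma \ref{lem:homotopy}(1) between the times $t_n$ and $t_n+s_k$ stays at bounded distance from $x_{t_n}$. So $f_{t_n+s_k}$ is a map to $N_\sigma$ inducing $\sigma\circ w_{s_k}(\omega')$. Its image has uniformly bounded diameter and contains a loop of uniformly bounded length representing the curve $w_{s_k}(\omega')o$. These curves converge to $\lambda^\pm(\omega')$ as $k\to\pm\infty$, so the lemma follows from (K2).
\end{proof}

\section{Kleinian targets inherit the Heegaard splitting}\label{sec:splitting}

We keep Convention \ref{conv}. Our aim is to find one good surface that is avoided by all the homotopies of Lemma \ref{lem:homotopy} except the nearby ones. This leads to Proposition \ref{prop:splitting}.

We start with two consequences of Lemma \ref{lem:nearby}.

\begin{lemma}\label{lem:return}
\begin{enumerate}
\item There is $P_0$ such that, for every $P$ and all large $n$, any two good times with $|t-t'|\le P$ and $d(x_t,x_{t'})\le3D+2$ satisfy $|t-t'|\le P_0$.
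\item Given $r$, for every sufficiently large $L$ and all large $n$, any two good times with $t'\ge t+L$ and $d(x_t,x_{t'})\le r$ form a $(B(r),L)$-match.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $P_0$ exceed $k_0$ and all the numbers $d(o,ho)/c$ with $h\in B(3D+2)$. If the claim fails, there is a sequence of counterexamples with $t'-t$ equal to a constant $k>P_0$. Take limits. The homotopy of Lemma \ref{lem:homotopy}(1) takes place in $N_\sigma$, so the element $h$ of Lemma \ref{lem:nearby} is $w_k(\omega')$. Then \eqref{eq:progress} gives $d(o,ho)\ge ck$, a contradiction.

(2) Fix $L\ge k_0$ and take limits along a sequence of counterexamples. By Lemma \ref{lem:nearby}, $\lambda^+(\omega'')=h\lambda^\pm(\omega')$ for some $h\in B(r)$ and some sign. By \eqref{eq:progress} and the hyperbolicity of $\CC$,
\[
\bigl(w_L(\omega'')o\ \big|\ h\,w_{\pm L}(\omega')o\bigr)\ge cL-d(o,ho)-O(1).
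\]
This is at least $cL/2$ once $L$ is large in terms of $B(r)$. For large $n$ we have $w_L(\omega'')=w_{t'}^{-1}w_{t'+L}$ and $w_{\pm L}(\omega')=w_t^{-1}w_{t\pm L}$, so $(t,t')$ is a match after all.
\end{proof}

Fix a rational $\epsilon>0$ so small that
\begin{equation}\label{eq:eps}
\frac{\PP(Q)-3\epsilon}{P_0+1}>34\,C\epsilon .
\end{equation}
List the good times as $t_1<\dots<t_J$, and put $t_0=0$ and $t_{J+1}=n$. From now on we write $f_j,F_j,x_j$ for $f_{t_j},F_{t_j},x_{t_j}$, and we put $x_0=x_1$. The \emph{weight} of an index $j\in[0,J]$ is $t_{j+1}-t_j$. Let $Z_j$ be the closed ball about $x_j$ whose radius is $C$ times the weight. For $1\le j<J$, it contains the homotopy from $F_j$ to $F_{j+1}$ given by Lemma \ref{lem:homotopy}. The balls $Z_0$ and $Z_J$ contain the null-homotopies of the meridians on $F_1$ and $F_J$.

Choose $R_n'\to\infty$ so slowly that only $o(n)$ times in $[0,n]$ are within $R_n'$ of a time that is not clear. An index $j\in[1,J]$ is \emph{regular} if $\theta^{t_j}\omega\in Q_\epsilon$ and all times within $R_n'$ of $t_j$ are clear. All other indices are \emph{irregular}. For each fixed $k$ and large $n$, every regular $j$ satisfies
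\begin{equation}\label{eq:returns}
t_{j+k}-t_j=\tau_k(\theta^{t_j}\omega).
\end{equation}
So there is $r\ge D+1$ such that $Z_j$ has radius at most $r$ whenever $j$ is regular. By the ergodic theorem, for large $n$ the irregular indices have total weight at most $2\epsilon n$, and there are at least $(\PP(Q)-3\epsilon)n$ regular indices. Note also that if we take a limit at regular indices, then by \eqref{eq:returns} and the continuity of $\tau_k$, Lemma \ref{lem:exit} applies to the surfaces $F_{j\pm k}$.

\begin{lemma}\label{lem:cross}
For every $L$ there is $P$ such that the following holds for large $n$. Let $j$ be regular, and let $F$ be a good surface with $d(x_j,F)\le r$. Then there is $k\in[1,P]$ such that $F$ separates $x_{j-k}$ from $x_{j+k}$, and $d(x_{j\pm l},F)>r$ whenever $k\le l\le k+L$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $P\to\infty$ and $n\to\infty$, and take a limit at the times $t_j$. By Lemma \ref{lem:nearby}, the inclusion of $F$ in $N_\sigma$ is a homotopy equivalence, so $F$ separates the two ends. Choose $Y=S\times[-y,y]$ containing the $(r+1)$-neighborhoods of all these surfaces $F$. By Lemma \ref{lem:exit} there is a fixed $k$ such that, for large $n$, the points $x_{j\pm l}$ with $k\le l\le k+L$ lie outside $Y$, and $x_{j-k},x_{j+k}$ lie on opposite sides of $Y$. A path of bounded length between the last two points crosses $F$ an odd number of times, and this remains true in $N_n$. Since $F$ separates $N_n$, the conclusion holds for this $k$, a contradiction.
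\end{proof}

\begin{lemma}\label{lem:cut}
There is $P$ such that, for all large $n$, some regular index $j$ satisfies $Z_i\cap F_j=\varnothing$ whenever $|i-j|>2P$.
\end{lemma}

\begin{proof}
Put $B=B(2r+D)$ and fix a positive rational $\eta\le\epsilon/(r+1)$. Choose $L$ large enough for Lemma \ref{lem:match} and for Lemma \ref{lem:return}(2) with this $B$, and then choose $P$ from Lemma \ref{lem:cross}.

Choose a maximal family of good surfaces at pairwise distance at least $1$, and call its members \emph{cut surfaces}. They separate $N_n$, so their dual graph is a tree. We regard each cut surface as belonging to one of its two sides, so that every point of $N_n$ determines a vertex of the tree.

For $1\le j<J$, list in order the cut surfaces that separate $x_j$ from $x_{j+1}$. We call the entries of this list \emph{letters of index $j$}. Each of them meets $Z_j$. Since the cut surfaces are at least $1$ apart, the number of these letters is at most $3C$ times the weight of $j$, and is at most $r+1$ if $j$ is regular. For the same reason, the number of surfaces on any one geodesic of the tree that meet $Z_j$ is at most $3C$ times the weight, for every $j\in[0,J]$.

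Concatenating the lists gives an edge path in the tree. Reduce it by repeatedly canceling two adjacent letters labeled by the same surface. The canceled pairs do not cross one another, and the \emph{surviving} letters form a geodesic. In particular, each cut surface labels at most one surviving letter.

Call a letter \emph{bad} if its index is irregular, or it cancels with a letter of irregular index, or it cancels with a letter whose index differs from its own by at least $L$. There are at most $12C\epsilon n$ letters of the first two kinds. Suppose that two letters with regular indices $i$ and $i'\ge i+L$ cancel. Then $Z_i$ and $Z_{i'}$ meet the same cut surface, so $d(x_i,x_{i'})\le2r+D$, and $(t_i,t_{i'})$ is a $(B,L)$-match by Lemma \ref{lem:return}(2). These matches form a non-crossing family. By Lemma \ref{lem:match} there are at most $(r+1)\eta n\le\epsilon n$ such pairs of letters. Altogether there are at most $14C\epsilon n$ bad letters.

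We claim the following.
\begin{enumerate}
\item[$(*)$] If $j$ is regular and $F$ is a cut surface with $d(x_j,F)\le r$, then $F$ labels a bad or surviving letter whose index is within $P$ of $j$.
\end{enumerate}
Let $k$ be given by Lemma \ref{lem:cross}. Then $F$ labels an odd number of the letters with indices in $[j-k,j+k-1]$. So one of these letters either survives or cancels with a letter whose index $i$ is outside that range. If $i$ is irregular, the letter is bad. If $i$ is regular, then $d(x_i,F)\le r$, so $|i-j|>k+L$, and again the letter is bad. This proves $(*)$.

By maximality, for each regular $j$ there is a cut surface within $D+1$ of $x_j$. Use it and $(*)$ to assign a letter to $j$. If $j$ and $j'$ are assigned the same letter, then $d(x_j,x_{j'})\le3D+2$ and $|j-j'|\le2P$. By \eqref{eq:returns} the difference $|t_j-t_{j'}|$ is bounded independently of $n$, and so it is at most $P_0$ by Lemma \ref{lem:return}(1). Hence the number of surviving letters is at least
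\[
\frac{(\PP(Q)-3\epsilon)n}{P_0+1}-14C\epsilon n .
\]
Their labels are distinct cut surfaces on a geodesic. At most $6C\epsilon n$ of these surfaces meet a ball of irregular index, and at most $14C\epsilon n$ label a bad letter. By \eqref{eq:eps}, one of them, say $F_j$, does neither.

If $Z_i$ meets $F_j$, then $i$ is regular, and by $(*)$ it is within $P$ of the index of the unique surviving letter labeled $F_j$. This applies in particular to $i=j$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:splitting}
For all large $n$, the manifold $N_n$ is homeomorphic to $M_n$, and $\rho^n$ induces an isomorphism $\pi_1M_n\to\Gamma_n$.
\end{proposition}

\begin{proof}
It suffices to show that every subsequence has a further subsequence on which this holds. Let $j$ and $P$ be given by Lemma \ref{lem:cut}, put $t=t_j$, and take a limit at these times. By Lemma \ref{lem:exit} there is a fixed $k>2P$ such that, for large $n$, the surfaces $F_{j-k}$ and $F_{j+k}$ lie on opposite sides of $F_j$ in $N_\sigma$.

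Choose a fixed compact product $Y=S\times[-y,y]\subset N_\sigma$ whose interior contains, for large $n$, the homotopies from $f_j\circ w_t^{-1}w_{t_{j\pm k}}$ to $f_{j\pm k}$. The embedded surface $F_j$ is incompressible in $Y$, and so is isotopic to a level surface. It therefore cuts $Y$ into two products $Y^\pm\supset F_{j\pm k}$. Retracting $Y$ onto $Y^\pm$, we may assume that each of the two homotopies takes place in the corresponding half. For large $n$ the product $Y$ embeds in $N_n$. Let $N^\pm\supset Y^\pm$ be the closures of the two components of $N_n\setminus F_j$.

The union of the balls $Z_i$ with $i\ge j+k$ is connected, contains $F_{j+k}$, and misses $F_j$. So it lies in $N^+$. Concatenating the homotopy in $Y^+$ with those in these balls, we find that the curves $f_j(w_t^{-1}w_n\Delta_W)$ are null-homotopic in $N^+$. By Dehn's lemma they bound disjoint disks there. Compressing $F_j$ along the disks gives a sphere, which bounds a ball since $N_n$ is irreducible. The ball does not contain $F_j$, because $\rho_t$ is nontrivial. Hence $N^+$ is the handlebody $w_t^{-1}w_nW$, with its boundary identified with $S$ by $f_j$.

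In the same way, the balls $Z_i$ with $i<j-k$ show that $N^-$ is the handlebody $w_t^{-1}V$. Thus $f_j\circ w_t^{-1}$, which induces $\rho^n$, extends to a homeomorphism $M_n\to N_n$.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{th:general}]
Let $\omega$ be as in Convention \ref{conv}. A finitely generated nonabelian torsion-free Kleinian group is a target. So if (2) failed for infinitely many $n$, we would contradict Proposition \ref{prop:splitting}.

For (1), suppose that for infinitely many $n$ we are given a homomorphism from $\pi_1M_n$ to the group of an orientable $3$-manifold whose image is not virtually solvable. By Lemma \ref{lem:good}, only finitely many of the images surject onto Fuchsian or tree targets. By Lemma \ref{lem:reduce}, the others are isomorphic to Kleinian targets. Proposition \ref{prop:splitting} now shows that for large $n$ the homomorphism is injective, and also that $M_n$ is hyperbolic.
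\end{proof}

Only the solvable quotients remain. This is where the stronger hypotheses of Theorem \ref{th:main} are used.

\begin{lemma}\label{lem:solvable}
Under the hypotheses of Theorem \ref{th:main}, the probability that $\pi_1M_n$ surjects onto an infinite virtually solvable fundamental group of an orientable $3$-manifold tends to zero.
\end{lemma}

\begin{proof}
Any finitely generated group of this kind surjects onto $\Z[\zeta]\rtimes\langle\zeta\rangle$, where $\zeta$ is a root of unity of order $1$, $2$, $3$, $4$ or $6$. If the first Betti number is positive, take $\zeta=1$. Otherwise it is the group of a closed manifold, which by geometrization is $\R P^3\#\R P^3$, a union of two twisted $I$-bundles over the Klein bottle, or a Seifert manifold over a Euclidean orbifold. It then surjects onto the infinite dihedral group or onto a Euclidean triangle group, and these have the stated form. None of the groups $\Z[\zeta]\rtimes\langle\zeta\rangle$ is perfect, which settles case (b).

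For case (a), let $q\equiv-1\pmod{12}$ be prime, and give $\F=\F_{q^2}$ the involution $\bar z=z^q$. There are $12^{2g}$ characters $\chi\colon\pi\to\F^\times$ with $\chi^{12}=1$, and they satisfy $\bar\chi=\chi^{-1}$. So the cup product defines a nondegenerate skew-Hermitian form on $H^1(S;\F_\chi)$. If $\chi$ extends over a handlebody $U$, then the image $\mathcal L_U$ of $H^1(U;\F_\chi)$ is Lagrangian. Let $E_\chi$ be the set of $w\in\Mod$ such that $\chi$ extends over both $V$ and $wW$, and $\mathcal L_V\cap\mathcal L_{wW}\ne0$.

If $\pi_1M_n$ surjects onto $\Z[\zeta]\rtimes\langle\zeta\rangle$, then reduction modulo $q$ gives an affine action on $\F$ with no fixed point, and so $w_n\in E_\chi$ for some $\chi$. Each $E_\chi$ is a union of cosets of the finite index normal subgroup $G_q$ of $\Mod$ that fixes every conjugacy class of homomorphisms $\pi\to\F\rtimes\F^\times$. We claim that $E_\chi$ has density at most $2g/q$ in $\Mod/G_q$.

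Choose standard generators of $\pi$ such that $\chi$ is trivial on all of them but at most one. Let $T_1,\dots,T_s$ be the Dehn twists about the generators on which $\chi$ is trivial. They preserve $\chi$, and act on $H^1(S;\F_\chi)$ as transvections $x\mapsto x\pm\langle x,v_i\rangle v_i$, where pairing with $v_i$ is evaluation on the $i$th of these generators. A cocycle vanishing on all of them is a coboundary, so $\bigcap_iv_i^\perp=0$.

Suppose that Lagrangians $\mathcal L,\mathcal L'$ meet in a subspace $I\not\subseteq v_i^\perp$. Then $\mathcal L\cap T_i\mathcal L'=I\cap v_i^\perp$. Indeed, if $x\in\mathcal L'$ and $T_ix\in\mathcal L$, then pairing with an element of $I\setminus v_i^\perp$ gives $\langle x,v_i\rangle=0$. Applying this for $i=1,\dots,s$ in turn, we find exponents $m_i\in\{0,1\}$ for which $T_s^{m_s}\cdots T_1^{m_1}\mathcal L'$ is transverse to $\mathcal L$. So the determinant of the pairing between these two subspaces is a nonzero polynomial in $m_1,\dots,m_s$. It has degree at most $1$ in each variable, so it vanishes on a proportion at most $s/q$ of $\F_q^s$. Thus for every $w$, a proportion at most $2g/q$ of the elements $T_s^{m_s}\cdots T_1^{m_1}w$ with $0\le m_i<q$ lie in $E_\chi$. Averaging over $w\in\Mod/G_q$ proves the claim.

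Choose $d\ge1$ with $\mu^{*d}(1)>0$. The induced walk on the finite group $G/(G\cap G_q)$ is irreducible and has period at most $d$. Therefore
\[
\limsup_{n\to\infty}\PP\Bigl[w_n\in\bigcup_\chi E_\chi\Bigr]\le d\,[\Mod:G]\,12^{2g}\,\frac{2g}{q}.
\]
Letting $q\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
In both cases $G$ contains an infinite normal subgroup of $\Mod$. So (1) follows from Theorem \ref{th:general}(1) and Lemma \ref{lem:solvable}.

For (2), let $f\colon M_n\to N$ have nonzero degree, where $\pi_1N$ is infinite. The image of $f_*$ has finite index, and so is infinite. Outside an event whose probability tends to zero, Lemma \ref{lem:solvable} shows that no such image is virtually solvable. The proof of Theorem \ref{th:general}(1) then shows that $f_*$ is injective and that $M_n$ is hyperbolic. Thus $\pi_1N$ contains a cocompact Kleinian group with finite index, and $N$ is hyperbolic by geometrization. By Theorem \ref{th:general}(2), $f_*$ is an isomorphism, and by Mostow rigidity $f$ is homotopic to a homeomorphism.
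\end{proof}

\end{document}
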